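\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\MCG}{\mathcal{MCG}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\Cur}{\mathcal{S}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\dist}{\mathrm{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp and uniform bounds for elliptic actions on Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a finite group of mapping classes of a finite type surface $S$, and let $X\in\TT(S)$ have an $H$-orbit of Teichm\"uller diameter $R$. We prove that the distance from $X$ to the fixed set of $H$ lies between $R/2$ and $R/2+1+\log\dim\TT(S)$. This follows from an equivariant coarse Helly theorem for balls, which shows that the Teichm\"uller metric itself is coarsely injective. We also prove that the distance is at most $\min\{2R+C,CR\}$, where $C$ does not depend on $S$ or $H$. Finally, an explicit family of examples shows that the logarithmic error in the first estimate has the optimal order.
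\end{abstract}

\maketitle

\section{Introduction}

Let $S=S_{g,n}$ be an oriented surface with $3g-3+n>0$. Write $\MCG(S)$ for its mapping class group, $(\TT(S),d_T)$ for its Teichm\"uller space with the Teichm\"uller metric, and $D=6g-6+2n$ for the dimension of $\TT(S)$.

By Kerckhoff's solution of the Nielsen Realization Problem \cite{Ker83}, the fixed set $\Fix(H)\subset\TT(S)$ of a finite subgroup $H\le\MCG(S)$ is nonempty. This paper concerns the quantitative form of the problem: if the orbit $H\cdot X$ has diameter at most $R$, how far can $X$ be from $\Fix(H)$?

The main theorem of Durham \cite{Dur14} bounds this distance by a constant $R'(R,S)$. Two improvements are known. First, $R'$ can be taken to be $K(S)R+C(S)$. For cyclic groups this is proved in \cite{Dur14}. In general it follows by combining Durham's theorem with the barycenters of Durham--Minsky--Sisto \cite{DMS} or Haettel--Hoda--Petyt \cite{HHP}; the former paper credits the case of finite orbits to Durham. These arguments go through quasiisometric models of $\TT(S)$, and so do not identify the slope $K(S)$. Second, $R'$ can be taken independent of $S$. This follows from Markovic's theorem \cite{Mar06} that a $K$-quasisymmetric group of the circle is $K_1(K)$-quasisymmetrically conjugate to a M\"obius group, applied to the lifts of $H$, together with the Douady--Earle extension \cite{DE86}. We know of no previous estimate for the growth in $R$ of this uniform bound.

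We strengthen both statements. Our first theorem determines the distance up to an explicit additive error.

\begin{theorem}[The distance to the fixed set is half the diameter]\label{t:half}
For every finite subgroup $H\le\MCG(S)$ and every $X\in\TT(S)$,
\[\tfrac12\diam_T(H\cdot X)\le d_T(X,\Fix(H))\le\tfrac12\diam_T(H\cdot X)+1+\log D.\]
\end{theorem}

Thus the set of $R$-almost-fixed points contains the $R/2$-neighborhood of $\Fix(H)$ and is contained in the $(R/2+1+\log D)$-neighborhood. It is important to use the whole orbit: Dowdall--Masur \cite{DM} give finite order elements $f$ for which $d_T(X,\Fix\langle f\rangle)$ is as large as $d_T(X,fX)$, up to additive error.

Our second theorem is linear in $R$ and independent of the surface.

\begin{theorem}[A uniform linear bound]\label{t:unif}
There is an absolute constant $C$ such that, for every $S$, every finite subgroup $H\le\MCG(S)$ and every $X\in\TT(S)$, with $R=\diam_T(H\cdot X)$,
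\[d_T(X,\Fix(H))\le\min\{2R+C,\ CR\}.\]
\end{theorem}

In other words, if each element of $H$ has a $K$-quasiconformal representative on $X$, then $H$ acts conformally on a surface which is $e^{2C}K^4$-quasiconformally equivalent to $X$, whatever the genus.

Theorem \ref{t:half} comes from a general property of Teichm\"uller balls.

\begin{theorem}[Coarse Helly property]\label{t:helly}
Let $H\le\MCG(S)$ be finite, possibly trivial. Let $\{(X_j,r_j)\}$ be a nonempty $H$-invariant subset of $\TT(S)\times[0,\infty)$ with $d_T(X_j,X_k)\le r_j+r_k$ for all $j,k$. Then some $Y\in\Fix(H)$ satisfies
\[d_T(X_j,Y)\le r_j+1+\log D\quad\text{for all }j.\]
\end{theorem}

For trivial $H$, this says that $(\TT(S),d_T)$ is \emph{coarsely injective}. The closest earlier result is that of \cite{HHP}, which constructs a different coarsely injective metric, quasiisometric to $d_T$. Coarse injectivity is not a quasiisometry invariant, and for $d_T$ it appears to be new. Haettel \cite{Hae} proved a linear analogue, for the symmetric space of $\mathrm{GL}_n(\RR)$, using John's ellipsoid.

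The error term cannot be made independent of $S$, and its order of growth is correct.

\begin{theorem}[The logarithmic error is necessary]\label{t:ex}
Let $S=S_{1,N^2}$ with $N\ge2$. There are a finite subgroup $H\le\MCG(S)$ and a Teichm\"uller ray $X_t$ such that
\[\liminf_{t\to\infty}\Big(\inf_{Y\in\TT(S)}\max_{h\in H}d_T(Y,hX_t)-\tfrac12\diam_T(H\cdot X_t)\Big)\ge\tfrac14\log\frac D8.\]
\end{theorem}

Here is an outline of the proofs. We use no hierarchies, and we use Kerckhoff's theorem only to obtain one fixed point $Z$, which may be arbitrarily far from $X$. In Section \ref{s:crofton}, we turn an $H$-invariant measure on the geodesics of $Z$ into a new fixed point, whose extremal lengths are controlled by the way the measure crosses itself. It remains to choose the measure. For Theorem \ref{t:helly}, the balls determine a set of weighted curves with pairwise intersection numbers at most one. In Section \ref{s:helly} we find a convex combination of these curves which dominates each of them up to the factor $eD$. For Theorem \ref{t:unif}, proved in Section \ref{s:unif}, the measure is the average of the Liouville currents of the orbit. All estimates there take place in the universal cover, which is why neither the genus nor the thin parts enter. Section \ref{s:ex} contains the examples.

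\section{Preliminaries}

\subsection{Conventions and notation}

We normalize $d_T$ to be half the logarithm of the extremal dilatation. A constant is \emph{absolute} if it depends on nothing, in particular not on $S$. Hyperbolic distance is written $\dist$, and $B(x,r)$ is a closed hyperbolic ball.

Let $\Cur$ be the set of isotopy classes of essential nonperipheral simple closed curves, $\ML$ the space of compactly supported measured laminations, and $i$ the intersection number. A \emph{weighted curve} is a positive multiple of an element of $\Cur$. Weighted curves are dense in $\ML$. A finite set of them \emph{fills} if every nonzero lamination has positive intersection number with one of its members.

\subsection{Extremal length}

The extremal length $\Ext_X(\gamma)$ of $\gamma\in\Cur$ is the supremum, over Borel conformal metrics on $X$, of the squared length of the class $\gamma$ divided by the area. Put $|\gamma|_X=\Ext_X(\gamma)^{1/2}$.

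\begin{theorem}[Kerckhoff \cite{Ker80}, Minsky \cite{Min93}, Gardiner--Masur \cite{GM91}]
The function $|\cdot|_X$ extends to a continuous function on $\ML$, homogeneous of degree one and positive away from $0$. For $X,Y\in\TT(S)$ and $\lambda\in\ML$,
\begin{align}
e^{d_T(X,Y)}&=\sup_{\gamma\in\Cur}\frac{|\gamma|_Y}{|\gamma|_X},\label{e:ker}\\
|\lambda|_X&=\sup_{\gamma\in\Cur}\frac{i(\lambda,\gamma)}{|\gamma|_X}.\label{e:dual}
\end{align}
In particular $i(\lambda,\lambda')\le|\lambda|_X|\lambda'|_X$ for all $\lambda,\lambda'\in\ML$.
\end{theorem}

For $\beta\in\Cur$, the \emph{Jenkins--Strebel differential} of $\beta$ on $X$ is the integrable holomorphic quadratic differential whose flat metric consists of one cylinder with core $\beta$ and height one \cite{Str84}. Its area is $\Ext_X(\beta)$. Collapsing the lifts of its closed trajectories gives an equivariant $1$-Lipschitz map from the universal cover to the tree dual to $\beta$. So the $k$th power of the deck transformation corresponding to $\gamma\in\Cur$ moves every point a flat distance at least $k\,i(\beta,\gamma)$.

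\subsection{Thurston measure and twisting}

The Thurston measure $\mu$ on $\ML$ is the scaling limit of the counting measure on integral multicurves. It is $\MCG(S)$-invariant and homogeneous of degree $D$. In the Dehn--Thurston coordinates $(m_j,t_j)$ of any pants decomposition, it is a multiple of Lebesgue measure; see \cite{PH92,Mir08}.

Given $\gamma\in\Cur$, choose such coordinates with $\gamma$ as the first pants curve, normalized so that the Dehn twist about $\gamma$ adds $m_1=i(\gamma,\cdot)$ to $t_1$. On the full measure set $U=\{m_1>0\}$, let $T_s$ be the flow which adds $s$ to $t_1$. It preserves $\mu$. The next lemma says that $T_s$ behaves like translation by $s\gamma$. Inequalities of this kind for multicurves appear in work of Luo \cite{Luo10}.

\begin{lemma}[Twisting inequalities]\label{l:twist}
For every weighted curve $\beta$, every $\lambda\in U$ and every $s>0$,
\begin{enumerate}
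\item $|i(\beta,T_{\pm s}\lambda)-i(\beta,\lambda)|\le s\,i(\beta,\gamma)$;
\item $2s\,i(\beta,\gamma)\le i(\beta,T_s\lambda)+i(\beta,T_{-s}\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\lambda$ is an integral multicurve, then $T_{\pm1}\lambda$ is obtained by resolving all the crossings of $\lambda\cup\gamma$ in the same sense. Hence $i(\beta,T_{\pm1}\lambda)\le i(\beta,\lambda)+i(\beta,\gamma)$. Iteration, homogeneity and continuity give (1).

Put $m=i(\gamma,\lambda)$. For a positive integer $k$, the lamination $T_{km}\lambda$ is the image of $\lambda$ under $k$ Dehn twists. By \cite[Proposition 3.4]{FM12}, extended to $\ML$ by homogeneity and continuity,
\[i(\beta,T_{km}\lambda)\ge km\,i(\beta,\gamma)-i(\beta,\lambda).\]
Choose $k$ with $km\ge 2s$. Then (1) gives
\[i(\beta,T_{2s}\lambda)\ge i(\beta,T_{km}\lambda)-(km-2s)\,i(\beta,\gamma)\ge2s\,i(\beta,\gamma)-i(\beta,\lambda).\]
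Replacing $\lambda$ by $T_{-s}\lambda$ gives (2).
\end{proof}

\subsection{Liouville currents}\label{s:liou}

A \emph{line} is an unoriented complete geodesic in $\HH^2$. The Liouville measure $L$ is the isometry-invariant measure on lines for which the set of lines meeting a segment has measure equal to the length of the segment \cite{Bon88}.

Two disjoint closed arcs $I,J\subset\partial\HH^2$ determine a \emph{box} $Q$, consisting of the lines with one endpoint in each. Let $\operatorname{mod}(Q)$ be the conformal modulus of the family of paths in $\HH^2$ joining $I$ to $J$. In the upper half-plane we can normalize $I=[-T,-1]$ and $J=[1,T]$. Then $\log T$ is the distance between the lines spanning the two complementary arcs, and $\operatorname{mod}(Q)$ is a continuous increasing function of $T$ which tends to $0$ as $T\to1$. Every line of $Q$ crosses the segment $[\sqrt{-1},T\sqrt{-1}]$, and the semicircles about $0$ with radii in $[1,T]$ join $I$ to $J$. Therefore
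\begin{equation}\label{e:box}
L(Q)\le\log T\le\pi\operatorname{mod}(Q).
\end{equation}

In Sections \ref{s:crofton}--\ref{s:unif}, we fix a finite subgroup $H\le\MCG(S)$ and a point $Z=\widetilde Z/\Gamma$ of $\Fix(H)$, where $\widetilde Z=\HH^2$. Then $H$ acts on $Z$ by isometries. Let $G\supset\Gamma$ be the Fuchsian group of all their lifts, and let $\GG$ be the space of lines in $\widetilde Z$.

For $X\in\TT(S)$, the marking gives a $\Gamma$-equivariant homeomorphism from $\partial\widetilde Z$ to the boundary of the universal cover $\widetilde X$. So each $\ell\in\GG$ corresponds to a line $\ell^X\subset\widetilde X$. Pulling $L$ back by $\ell\mapsto\ell^X$ gives a $\Gamma$-invariant measure $L_X$ on $\GG$. The group $G$ permutes the measures $L_{hX}$, $h\in H$, and preserves their sum.

\begin{lemma}\label{l:mass}
For each $r>0$ there is $C(r)$, depending only on $r$, such that for all $X,X'\in\TT(S)$ and $x\in\widetilde X$,
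\[L_{X'}\{\ell:\dist(x,\ell^X)\le r\}\le C(r)\,e^{2d_T(X,X')}.\]
\end{lemma}

\begin{proof}
The lines meeting $B(x,r)$ form a compact set, so finitely many boxes of modulus at most one cover it. By homogeneity of $\HH^2$, their number can be taken to depend only on $r$. A lift of the Teichm\"uller map $X\to X'$ multiplies moduli by at most $e^{2d_T(X,X')}$. Now apply \eqref{e:box} in $\widetilde X'$.
\end{proof}

\section{Fixed points from invariant measures}\label{s:crofton}

In this section we build a point of $\Fix(H)$ from a $G$-invariant measure on $\GG$. The construction is a smoothed form of the square complex dual to a system of curves; see \cite{AGPS,Cos18} for related uses of such complexes. Smoothing lets us treat curves and Liouville currents in the same way, and it preserves all symmetries.

Fix a smooth odd function $\chi$ with $\chi'>0$ on $(-1,1)$ and $\chi=\frac12$ on $[1,\infty)$, and fix $\eta\in(0,1]$. For $\ell\in\GG$, let $r_\ell$ be the signed distance to $\ell$, and set
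\[u_\ell=\chi(r_\ell/\eta),\qquad a_\ell=du_\ell.\]
These are defined up to sign, and $a_\ell$ vanishes outside the $\eta$-neighborhood of $\ell$. In the hyperboloid model, $\sinh r_\ell$ is a linear function. Consequently, for $\ell\ne\ell'$ the map $(r_\ell,r_{\ell'}):\widetilde Z\to\RR^2$ is at most two-to-one, and it is a diffeomorphism if the lines cross. The area formula gives
\begin{equation}\label{e:wedge}
\int_{\widetilde Z}|a_\ell\wedge a_{\ell'}|\le2\ \text{ always},\qquad\int_{\widetilde Z}|a_\ell\wedge a_{\ell'}|=1\ \text{ if $\ell$ crosses $\ell'$}.
\end{equation}

Call a measure on $\GG$ \emph{bounded} if the measure of the set of lines meeting $B(z,1)$ is bounded independently of $z$. Each $L_X$ is bounded, by Lemma \ref{l:mass}. For bounded measures $\nu,\nu'$, define a seminorm on tangent vectors and an area density by
\[N_\nu(v)=\int|a_\ell(v)|\,d\nu(\ell),\qquad\omega(\nu,\nu')=\iint|a_\ell\wedge a_{\ell'}|\,d\nu(\ell)\,d\nu'(\ell').\]
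Both are bounded relative to the hyperbolic metric, and both descend to $Z$ when the measures are $\Gamma$-invariant.

\begin{proposition}[The fixed point of a measure]\label{p:crofton}
Let $\nu_1,\dots,\nu_k$ be bounded $\Gamma$-invariant measures on $\GG$ whose sum is $G$-invariant. Let $\epsilon>0$ and $\nu=\sum_j\nu_j+\epsilon L_Z$. Then there is $Y\in\Fix(H)$ with the following property. Suppose that $\gamma\in\Cur$, $b\ge0$ and Borel functions $m_j:Z\to[0,\infty)$ satisfy
\[\int_c\sum_jm_jN_{\nu_j}(\dot c)\ge b\]
for every rectifiable closed curve $c$ in the class $\gamma$. Then
\[b^2\le(1+\epsilon)\,\Ext_Y(\gamma)\sum_j\int_Zm_j^2\,\omega(\nu_j,\nu).\]
\end{proposition}

\begin{proof}
At each point we put the covectors $a_\ell$ in isotropic position, following the idea of Lewis \cite{Lew78}. Fix $z\in\widetilde Z$, and ignore the lines with $a_\ell(z)=0$. The inner products $\sigma$ on $T_z\widetilde Z$ with the hyperbolic area form make up a hyperbolic plane. On this plane, consider
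\[s_z(\sigma)=\int|a_\ell(z)|_\sigma\,d\nu(\ell).\]
Along a geodesic, the integrand has the form $(e^tx^2+e^{-t}y^2)^{1/2}$, where $(x,y)$ are the coordinates of $a_\ell(z)$ in an orthonormal frame. So $s_z$ is strictly convex. The distribution of $\pm a_\ell(z)$ under $L_Z$ is rotation invariant and the same at all points. Hence $s_z(\sigma)\ge c\epsilon\Lambda(\sigma)$, where $c>0$ is independent of $z$ and $\Lambda(\sigma)$ is the largest $\sigma$-norm of a hyperbolic unit covector. The value of $s_z$ at the hyperbolic inner product is bounded independently of $z$, since $\nu$ is bounded. It follows that $s_z$ has a unique minimizer $\sigma_z$, and that $\Lambda(\sigma_z)$ is bounded. By uniqueness, $\sigma=(\sigma_z)$ is a continuous $G$-invariant Riemannian metric.

Write $s=s_z(\sigma_z)$, and measure norms with $\sigma$. Differentiating at the minimum gives $\int(x^2-y^2)/|a_\ell|\,d\nu=0$ in every orthonormal frame, while $\int(x^2+y^2)/|a_\ell|\,d\nu=s$. Thus
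\begin{equation}\label{e:iso}
\int\frac{a_\ell(v)^2}{|a_\ell|}\,d\nu(\ell)=\frac s2|v|^2\quad\text{for all }v\in T_z\widetilde Z.
\end{equation}
Identify area densities with functions by means of the area form. For any nonzero covector $\xi$, \eqref{e:iso} gives
\begin{equation}\label{e:lower}
\int|\xi\wedge a_\ell|\,d\nu\ge\int\frac{|\xi\wedge a_\ell|^2}{|\xi||a_\ell|}\,d\nu=\frac s2|\xi|.
\end{equation}

Given the functions $m_j$, define $\rho\ge0$ by $\rho^2=\frac s2\sum_jm_j^2\int|a_\ell|\,d\nu_j$. The Cauchy--Schwarz inequality with \eqref{e:iso}, and then \eqref{e:lower}, give
\[\sum_jm_jN_{\nu_j}(v)\le\rho|v|,\qquad\rho^2\le\sum_jm_j^2\,\omega(\nu_j,\nu).\]

Using a partition of unity, choose a smooth $G$-invariant metric $\sigma'$ with $\sigma\le\sigma'\le(1+\epsilon)\sigma$. It does not depend on the $m_j$. Its conformal class has bounded dilatation with respect to $Z$, so it defines a point $Y\in\TT(S)$. Since $H$ acts conformally on $Y$, we have $Y\in\Fix(H)$. In the conformal metric $\rho^2\sigma'$, the class $\gamma$ has length at least $b$ and the area is at most $(1+\epsilon)\sum_j\int_Zm_j^2\omega(\nu_j,\nu)$. The conclusion now follows from the definition of extremal length.
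\end{proof}

\section{The coarse Helly property}\label{s:helly}

We now prove Theorems \ref{t:helly} and \ref{t:half}.

\subsection{A dominating combination of curves}

The following proposition plays the role of John's ellipsoid theorem. Its proof is modeled on the optimal design argument of Kiefer--Wolfowitz \cite{KW60}, with Thurston measure in place of the determinant and twisting in place of translation.

\begin{proposition}\label{p:john}
Let $\mathcal B$ be a finite, filling, $H$-invariant set of weighted curves. There is an $H$-invariant probability vector $w=(w_\beta)_{\beta\in\mathcal B}$ such that $i_w=\sum_\beta w_\beta\,i(\beta,\cdot)$ satisfies
\[i(\beta,\gamma)\le eD\,i_w(\gamma)\quad\text{for all }\beta\in\mathcal B,\ \gamma\in\Cur.\]
\end{proposition}

\begin{proof}
On the simplex of probability vectors, define
\[F(w)=\int_{\ML}e^{-i_w}\,d\mu\in(0,\infty].\]
If all $w_\beta$ are positive, then $\{i_w\le1\}$ is compact, and $F(w)$ is finite by homogeneity of $\mu$. The function $F$ is convex and $H$-invariant, and it is lower semicontinuous by Fatou's lemma. So it attains its minimum, and after averaging it does so at an $H$-invariant vector $w$.

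Fix $\beta\in\mathcal B$ and $\tau>0$. Comparing $w$ with $(w+\tau\delta_\beta)/(1+\tau)$ and using homogeneity, we get
\[F(w)\le(1+\tau)^D\int e^{-i_w-\tau i(\beta,\cdot)}\,d\mu.\]
Therefore
\[\int\frac{1-e^{-\tau i(\beta,\cdot)}}\tau\,e^{-i_w}\,d\mu\le\frac{1-(1+\tau)^{-D}}\tau F(w)\le DF(w).\]
Letting $\tau\to0$ gives
\begin{equation}\label{e:mean}
\int i(\beta,\lambda)\,e^{-i_w(\lambda)}\,d\mu(\lambda)\le DF(w).
\end{equation}

Now fix $\gamma\in\Cur$, with twist flow $T_s$, and put $a=i_w(\gamma)$. Lemma \ref{l:twist}(1) gives $e^{-i_w(\lambda)}\le e^{sa}e^{-i_w(T_{\pm s}\lambda)}$. Multiply Lemma \ref{l:twist}(2) by $e^{-i_w(\lambda)}$ and integrate. Since $T_{\pm s}$ preserve $\mu$, we obtain from \eqref{e:mean} that
\[2s\,i(\beta,\gamma)F(w)\le e^{sa}\sum_\pm\int i(\beta,T_{\pm s}\lambda)\,e^{-i_w(T_{\pm s}\lambda)}\,d\mu(\lambda)\le2e^{sa}DF(w).\]
Thus $i(\beta,\gamma)\le De^{sa}/s$ for all $s>0$. Take $s=1/a$ if $a>0$, and let $s\to\infty$ if $a=0$.
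\end{proof}

\subsection{Curves with bounded intersections are simultaneously short}

\begin{proposition}\label{p:short}
Let $\mathcal A$ be an $H$-invariant set of weighted curves which contains a finite filling set. Suppose that $i(\beta,\beta')\le1$ for all $\beta,\beta'\in\mathcal A$. Then some $Y\in\Fix(H)$ satisfies $|\beta|_Y\le eD$ for all $\beta\in\mathcal A$.
\end{proposition}

\begin{proof}
For a finite, filling, $H$-invariant subset $\mathcal B\subset\mathcal A$ and $\delta>0$, consider the closed set
\[\mathcal Y(\mathcal B,\delta)=\{Y\in\Fix(H):|\beta|_Y\le(1+\delta)eD\text{ for all }\beta\in\mathcal B\}.\]
As $\mathcal B$ fills, there is $c>0$ with $\sum_{\beta\in\mathcal B}i(\beta,\gamma)\ge c|\gamma|_Z$ for all $\gamma$. By \eqref{e:dual}, the ratio $|\gamma|_Z/|\gamma|_Y$ is then bounded uniformly over $\gamma\in\Cur$ and $Y\in\mathcal Y(\mathcal B,\delta)$. So $\mathcal Y(\mathcal B,\delta)$ is compact, by \eqref{e:ker}. Any finite intersection of these sets contains another one, so it suffices to show that each is nonempty.

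Take $w$ from Proposition \ref{p:john}. For $\beta=t\alpha\in\mathcal B$, with $\alpha\in\Cur$, put mass $tw_\beta$ on each lift of the $Z$-geodesic representing $\alpha$. Summing over $\beta$ gives a bounded $G$-invariant measure $\nu_1$ on $\GG$. Choose $\eta$ so small that distinct noncrossing lines in its support are more than $2\eta$ apart.

The $\eta$-neighborhood of each of the closed geodesics $\alpha$ is an embedded annulus. A closed curve $c$ in the class $\gamma$ meets each equidistant curve of this annulus at least $i(\alpha,\gamma)$ times. Integrating over these curves shows that $\int_cN_{\nu_1}(\dot c)\ge i_w(\gamma)$. Also, by \eqref{e:wedge} and the choice of $\eta$,
\[\int_Z\omega(\nu_1,\nu_1)=\sum_{\beta,\beta'\in\mathcal B}w_\beta w_{\beta'}\,i(\beta,\beta')\le1.\]
Finally, $\int_Z\omega(\nu_1,L_Z)$ is finite, because the density is bounded and $Z$ has finite area.

Apply Proposition \ref{p:crofton} with $k=1$, $m_1=1$ and $\epsilon$ sufficiently small. We obtain $Y\in\Fix(H)$ with $i_w(\gamma)\le(1+\delta)|\gamma|_Y$ for all $\gamma\in\Cur$. Then $i(\beta,\gamma)\le(1+\delta)eD|\gamma|_Y$ for all $\beta\in\mathcal B$, and \eqref{e:dual} shows that $Y\in\mathcal Y(\mathcal B,\delta)$.
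\end{proof}

\subsection{Proofs of Theorems \ref{t:helly} and \ref{t:half}}

\begin{proof}[Proof of Theorem \ref{t:helly}]
Let $\mathcal A$ consist of the weighted curves $\gamma/(e^{r_j}|\gamma|_{X_j})$, for all $j$ and all $\gamma\in\Cur$. This set is $H$-invariant and contains a multiple of every curve. If $\beta,\beta'\in\mathcal A$ come from the indices $j,k$, then \eqref{e:dual} and \eqref{e:ker} give
\[i(\beta,\beta')\le|\beta|_{X_j}|\beta'|_{X_j}\le e^{-r_j}\,e^{d_T(X_j,X_k)}\,e^{-r_k}\le1.\]
By Proposition \ref{p:short}, some $Y\in\Fix(H)$ satisfies $|\gamma|_Y\le eD\,e^{r_j}|\gamma|_{X_j}$ for all $\gamma$ and $j$. By \eqref{e:ker}, $d_T(X_j,Y)\le r_j+1+\log D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:half}]
If $Y\in\Fix(H)$, then $d_T(hX,h'X)\le2d_T(X,Y)$ for all $h,h'\in H$, which gives the lower bound. For the upper bound, apply Theorem \ref{t:helly} to the points $hX$, all with radius $\frac12\diam_T(H\cdot X)$.
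\end{proof}

\section{A linear bound independent of the surface}\label{s:unif}

The aim of this section is Theorem \ref{t:unif}. We will apply Proposition \ref{p:crofton} to the Liouville currents of an orbit. This requires a comparison between $\widetilde Z$ and $\widetilde X$ with absolute constants, although we have no bound on $d_T(X,Z)$. Only the smoothing scale $\eta$ will depend on that distance.

\subsection{Comparing universal covers}

\begin{lemma}\label{l:phi}
There are absolute constants $C_0,C_1>0$ with the following property. For each $X\in\TT(S)$ and all sufficiently small $\eta$, there is a $\Gamma$-equivariant Borel map $\Phi:\widetilde Z\to\widetilde X$ such that:
\begin{enumerate}
\item if $\dist(z,\ell)\le\eta$, then $\dist(\Phi(z),\ell^X)\le C_0$;
\item if $\dist(z,z')\le\eta$, then $\dist(\Phi(z),\Phi(z'))\le2C_0$;
\item every rectifiable path $c$ from $z$ to $z'$ has $\int_cN_{L_X}(\dot c)\ge\dist(\Phi(z),\Phi(z'))-C_1$.
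\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $\ell_0^X$ and $\ell^X$ are more than one apart. By \eqref{e:box}, the box between them has modulus at least $1/\pi$. The corresponding box in $\widetilde Z$ has modulus at least $e^{-2d_T(X,Z)}/\pi$, which bounds $\dist(\ell_0,\ell)$ below. So, for small $\eta$, lines at most $4\eta$ apart in $\widetilde Z$ correspond to lines at most one apart in $\widetilde X$.

Fix $z$, and let $P$ be the compact family of lines $\ell^X$ with $\dist(z,\ell)\le2\eta$. Any two of its members are at most one apart. We claim that some point is within an absolute distance $C_0$ of all of them. This is a case of the Helly property of hyperbolic spaces \cite{CDV}; we recall the argument. Fix $o\in\widetilde X$, let $\ell_0^X\in P$ be farthest from $o$, and let $p$ be its closest point to $o$. Given $\ell^X\in P$, let $p'$ be its closest point to $o$, and choose $y\in\ell_0^X$ and $y'\in\ell^X$ with $\dist(y,y')\le2$. The triangle $o,p,y$ has a right angle at $p$, so $p$ is uniformly close to $[o,y]$. By thinness of quadrilaterals, $p$ is uniformly close to $[y,y']\cup[y',p']\cup[p',o]$. If it is close to $[p',o]$, then it is close to $p'$, because $\dist(o,p')\le\dist(o,p)$. In every case $p$ is uniformly close to $\ell^X$, proving the claim.

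Divide a Borel fundamental domain for $\Gamma$ into countably many Borel sets of diameter at most $\eta$. Choose a point $z$ in each set, and let $\Phi$ take the corresponding value $p$ on the whole set. Extend $\Phi$ equivariantly. Then (1) holds.

Suppose $\dist(\Phi(z),\ell^X)>C_0$. Then $\dist(z,\ell)>\eta$ by (1). Moreover, $z$ and $\Phi(z)$ lie on corresponding sides of $\ell$ and $\ell^X$. Indeed, if $\ell_0$ is a line through $z$ disjoint from $\ell$, then $\ell_0^X$ lies on the corresponding side of $\ell^X$ and passes within $C_0$ of $\Phi(z)$.

Consequently, if $\ell^X$ separates $B(\Phi(z),C_0)$ from $B(\Phi(z'),C_0)$ and meets neither ball, then $\ell$ separates $z$ from $z'$ and is more than $\eta$ from both. Applying this to the perpendicular bisector of $[\Phi(z),\Phi(z')]$ proves (2). Each such line has $|u_\ell(z)-u_\ell(z')|=1$. The $L_X$-measure of the set of such lines is at least $\dist(\Phi(z),\Phi(z'))-C_1$, where $C_1$ is twice the Liouville measure of the set of lines meeting a ball of radius $C_0$. This proves (3).
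\end{proof}

\subsection{Transporting a flat metric}

For $X\in\TT(S)$ and a measure $\nu$ on $\GG$, set
\[A_X(\nu)=\sup_{x\in\widetilde X}\nu\{\ell:\dist(x,\ell^X)\le C_0+1\}.\]
Lemma \ref{l:mass} gives an absolute constant $C_2$ with
\begin{equation}\label{e:A}
A_X(L_{X'})\le C_2\,e^{2d_T(X,X')}.
\end{equation}

\begin{lemma}\label{l:weight}
There is an absolute constant $C_3$ with the following property. Let $X$ and $\eta$ be as in Lemma \ref{l:phi}, and let $\beta\in\Cur$. Then there is a Borel function $m:Z\to[0,\infty)$ such that:
\begin{enumerate}
\item $\int_cmN_{L_X}(\dot c)\ge i(\beta,\gamma)$ for every $\gamma\in\Cur$ and every rectifiable closed curve $c$ in the class $\gamma$;
\item $\int_Zm^2\,\omega(L_X,\nu)\le C_3A_X(\nu)\,\Ext_X(\beta)$ for every bounded $\Gamma$-invariant measure $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the flat metric of the Jenkins--Strebel differential of $\beta$, lifted to $\widetilde X$, as $f\,ds$, where $ds$ is hyperbolic length. Thus $\int_Xf^2\,dA=\Ext_X(\beta)$. Put
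\[r=C_1+1+2C_0,\qquad M(x)=\max_{B(x,2r)}f,\qquad m=r\,M\circ\Phi.\]
The function $m$ is $\Gamma$-invariant, so it descends to $Z$.

For (1), lift the $k$-fold iterate of $c$ to a path $\tilde c$ starting at time $t_0$, and subdivide $\tilde c$ into arcs of diameter at most $\eta$. Given $t_j$, put $x_j=\Phi(\tilde c(t_j))$, and let $t_{j+1}$ be the first later subdivision time $t$ with $\dist(x_j,\Phi(\tilde c(t)))\ge C_1+1$. Continue for as long as possible, ending with $t_p$.

By Lemma \ref{l:phi}(2), $\Phi\circ\tilde c$ maps $[t_j,t_{j+1}]$ into $B(x_j,r)$. On this interval we therefore have $m\ge r\max_{B(x_j,r)}f$, and the right side bounds the flat length of $[x_j,x_{j+1}]$. By Lemma \ref{l:phi}(3), this part of $\tilde c$ has $N_{L_X}$-length at least one. Summing over $j$, we see that the flat distance from $x_0$ to $x_p$ is at most $k\int_cmN_{L_X}(\dot c)$. The endpoint of $\tilde c$ is sent by $\Phi$ to the translate $\gamma^kx_0$. This point is within hyperbolic distance $r$ of $x_p$, and so within flat distance $rM(\gamma^kx_0)=rM(x_0)$. Hence
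\[k\,i(\beta,\gamma)\le k\int_cmN_{L_X}(\dot c)+rM(x_0).\]
Dividing by $k$ and letting $k\to\infty$ proves (1).

For (2), we write $\prec$ for an inequality up to an absolute multiplicative constant. Let $\theta=\Phi_*\omega(L_X,\nu)$, a $\Gamma$-invariant measure on $\widetilde X$. If $a_\ell$ is nonzero somewhere on $\Phi^{-1}(B(x,1))$, then $\dist(x,\ell^X)\le C_0+1$ by Lemma \ref{l:phi}(1). So \eqref{e:wedge} and \eqref{e:A} give
\[\theta(B(x,1))\le2A_X(L_X)A_X(\nu)\le2C_2A_X(\nu).\]
Covering by unit balls, we get $\theta(B(x,2r+1))\prec A_X(\nu)$ for all $x$.

The differential is holomorphic on $\widetilde X$. The mean value inequality, in a disk model centered at $y$, gives $f(y)^2\prec\int_{B(y,1)}f^2\,dA$. Hence $M(x)^2\prec\int_{B(x,2r+1)}f^2\,dA$. Now integrate $f(y)^2\,d\theta(x)\,dA(y)$ over $\{(x,y):\dist(x,y)\le2r+1\}/\Gamma$ in the two possible orders. This yields
\[\int_Zm^2\,\omega(L_X,\nu)=r^2\int_XM^2\,d\theta\prec\int_Xf(y)^2\,\theta(B(y,2r+1))\,dA(y)\prec A_X(\nu)\,\Ext_X(\beta).\qedhere\]
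\end{proof}

\subsection{Small orbits}

To obtain a bound which vanishes with $R$, we use iterated averaging, in the spirit of Grove--Karcher \cite{GK73}.

\begin{lemma}\label{l:small}
If $R=\diam_T(H\cdot X)\le1/600$, then $d_T(X,\Fix(H))\le8R$.
\end{lemma}

\begin{proof}
We use the following classical facts \cite{GL00}. The rescaled Bers embedding identifies $\TT(S)$ with a domain $\Omega$ in a complex normed space, with $X$ at $0$, such that $\{\|x\|<1\}\subset\Omega\subset\{\|x\|<3\}$. Mapping classes act holomorphically, and $d_T$ is the Kobayashi metric. Therefore $\|x\|\le3d_T(0,x)$ on $\Omega$. Also $d_T(x,y)\le\operatorname{artanh}(\|x-y\|/\varrho)$ whenever the open norm ball of radius $\varrho$ about $x$ contains $y$ and lies in $\Omega$.

The points $x_h=h(0)$ and their mean $\bar x$ have norm at most $3R$. By Cauchy's estimates, on the ball $\|x\|\le\frac12$ each $h\in H$ differs from an affine map by at most $\sum_{k\ge2}3\|x\|^k\le6\|x\|^2$. Affine maps commute with averaging, and the mean of the points $h(x_{h'})=x_{hh'}$, $h'\in H$, is $\bar x$. So $\|h(\bar x)-\bar x\|\le2\cdot6(3R)^2=108R^2$. Consequently
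\[d_T(\bar x,h\bar x)\le\operatorname{artanh}(216R^2)\le R/2,\qquad d_T(X,\bar x)\le\operatorname{artanh}(3R)\le4R.\]
We have halved the diameter of the orbit by moving at most $4R$. Repeating this step gives a Cauchy sequence, whose limit is fixed by $H$ and lies within $8R$ of $X$.
\end{proof}

\subsection{Proof of Theorem \ref{t:unif}}

Put $K=e^{2R}$, and choose $\eta$ so that Lemma \ref{l:phi} holds for every point of $H\cdot X$. Let $Y\in\Fix(H)$ be given by Proposition \ref{p:crofton} for
\[\nu_h=\frac1{|H|}L_{hX}\quad(h\in H),\qquad\epsilon=e^{-2d_T(X,Z)}\le1,\qquad\nu=\sum_h\nu_h+\epsilon L_Z.\]
Since $d_T(hX,Z)=d_T(X,Z)$, inequality \eqref{e:A} gives $A_{hX}(\nu)\le C_2(K+1)\le2C_2K$ for each $h$.

Fix $\beta,\gamma\in\Cur$, and let $m_h$ be the function given by Lemma \ref{l:weight} for $hX$ and $\beta$. By part (1) of that lemma, the hypothesis of Proposition \ref{p:crofton} holds with $b=i(\beta,\gamma)$. By part (2) and \eqref{e:ker},
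\[i(\beta,\gamma)^2\le2\,\Ext_Y(\gamma)\cdot\frac1{|H|}\sum_h2C_2C_3K\,\Ext_{hX}(\beta)\le4C_2C_3K^2\,\Ext_X(\beta)\,\Ext_Y(\gamma).\]
Taking the supremum over $\gamma$ in \eqref{e:dual} gives $|\beta|_Y\le2\sqrt{C_2C_3}\,K|\beta|_X$. The point $Y$ does not depend on $\beta$, so \eqref{e:ker} gives
\[d_T(X,Y)\le2R+C_4\]
for an absolute constant $C_4>0$. If $R\ge1/600$, this is at most $(2+600C_4)R$. Lemma \ref{l:small} covers the remaining values of $R$. \qed

\section{Necessity of the logarithmic error}\label{s:ex}

In this last section we build the examples of Theorem \ref{t:ex}. The idea is to pinch one curve of a grid whose curves meet pairwise at most once, but cannot all be short on the same surface.

\begin{proof}[Proof of Theorem \ref{t:ex}]
Let $Z$ be the torus $\RR^2/N\ZZ^2$, punctured at the $N^2$ points of $\ZZ^2/N\ZZ^2$, so that $D=2N^2$. Let $H$ be generated by the integer translations and the quarter turn about the origin. It fixes $Z$. Let $\alpha$ be the horizontal curve at height $\frac12$. Its orbit is a grid of $N$ horizontal and $N$ vertical curves, and $i(\alpha,h\alpha)\le1$ for all $h\in H$.

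\medskip\noindent\underline{Claim 1}: For every $Y\in\TT(S)$, we have $\max_h|h\alpha|_Y^2\ge N/2$.\medskip

The curves of the grid are pairwise nonisotopic and in minimal position, and no three of them cross pairwise. So the union of their $Y$-geodesic representatives is isotopic to the grid \cite[Lemma 2.9]{FM12}, and it cuts $Y$ into once-punctured quadrilaterals. The area of each is at most its perimeter: lift it to the cusp cover, and apply Stokes' theorem to the unit covector field $dx/y$. The total area is $2\pi N^2$, so the $2N$ geodesics have total length at least $\pi N^2$. One of them has length at least $\pi N/2$. Extremal length is at least $1/\pi$ times hyperbolic length \cite{Mas85}, and Claim 1 follows.

Let $X_t$ be the unit speed Teichm\"uller ray from $Z$ which pinches $\alpha$, determined by its Jenkins--Strebel differential. Then $|\alpha|_{X_t}=e^{-t}|\alpha|_Z$. By \eqref{e:ker} and Claim 1, every $Y\in\TT(S)$ satisfies
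\begin{equation}\label{e:rad}
\max_hd_T(Y,hX_t)\ge\max_h\log\frac{|h\alpha|_Y}{|h\alpha|_{hX_t}}\ge t-\log|\alpha|_Z+\tfrac12\log\frac N2.
\end{equation}

\medskip\noindent\underline{Claim 2}: $\limsup_{t\to\infty}\big(\diam_T(H\cdot X_t)-2t\big)\le-2\log|\alpha|_Z$.\medskip

This is an instance of Miyachi's formula for Gromov products \cite{Miy14}; we give a direct argument. By results of Kerckhoff \cite{Ker80} and Walsh \cite{Wal19},
\begin{equation}\label{e:asym}
\lim_{t\to\infty}e^{-t}|\lambda|_{X_t}=\frac{i(\alpha,\lambda)}{|\alpha|_Z}\quad\text{for all }\lambda\in\ML.
\end{equation}
The convergence is monotone by \eqref{e:ker}, and so uniform on compact sets by Dini's theorem. Fix $h\in H$. By the triangle inequality, $\psi(s,t)=\exp(d_T(X_s,hX_t)-s-t)$ is nonincreasing in each variable. Applying \eqref{e:ker}, then \eqref{e:asym} for the ray $hX_t$, and then \eqref{e:dual}, we get
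\[\limsup_{t\to\infty}\psi(t,t)\le\lim_{t\to\infty}\psi(s,t)=e^{-s}\sup_{\gamma\in\Cur}\frac{i(h\alpha,\gamma)}{|\alpha|_Z|\gamma|_{X_s}}=\frac{e^{-s}|h\alpha|_{X_s}}{|\alpha|_Z}.\]
As $s\to\infty$, the right side tends to $i(\alpha,h\alpha)/|\alpha|_Z^2\le|\alpha|_Z^{-2}$. This proves Claim 2.

Combining \eqref{e:rad} with Claim 2 gives the lower bound $\frac12\log\frac N2=\frac14\log\frac D8$.
\end{proof}

\begin{remark}[The best uniform slope]
For $Y\in\Fix(H)$ we have $d_T(Y,X_t)=\max_hd_T(Y,hX_t)$. So on these surfaces, the constant $1+\log D$ cannot be lowered below $\frac14\log\frac D8$ in either Theorem \ref{t:half} or Theorem \ref{t:helly}. In particular, the slope $2$ in Theorem \ref{t:unif} cannot be replaced by $\frac12$. We do not know the infimum of the slopes which admit an absolute additive constant. Our results place it in $[\frac12,2]$.
\end{remark}

\begin{thebibliography}{AGPS17}
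\bibitem[AGPS17]{AGPS} T. Aougab, J. Gaster, P. Patel, J. Sapir. Building hyperbolic metrics suited to closed curves and applications to lifting simply. Math. Res. Lett. 24 (2017).
\bibitem[Bon88]{Bon88} F. Bonahon. The geometry of Teichm\"uller space via geodesic currents. Invent. Math. 92 (1988).
\bibitem[CDV17]{CDV} V. Chepoi, F. Dragan, Y. Vax\`es. Core congestion is inherent in hyperbolic networks. Proc. SODA (2017).
\bibitem[Cos18]{Cos18} M. Cossarini. Discrete surfaces with length and area and minimal fillings of the circle. Thesis, IMPA, 2018.
\bibitem[DE86]{DE86} A. Douady, C. Earle. Conformally natural extension of homeomorphisms of the circle. Acta Math. 157 (1986).
\bibitem[DM23]{DM} S. Dowdall, H. Masur. Counting mapping classes by Nielsen--Thurston type. arXiv:2305.03721.
\bibitem[Dur14]{Dur14} M. G. Durham. Elliptic actions on Teichm\"uller space. arXiv:1412.8559.
\bibitem[DMS23]{DMS} M. G. Durham, Y. Minsky, A. Sisto. Stable cubulations, bicombings, and barycenters in mapping class groups. Geom. Topol. 27 (2023). arXiv:2009.13647.
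\bibitem[FM12]{FM12} B. Farb, D. Margalit. A primer on mapping class groups. Princeton University Press, 2012.
\bibitem[GL00]{GL00} F. Gardiner, N. Lakic. Quasiconformal Teichm\"uller theory. American Mathematical Society, 2000.
\bibitem[GM91]{GM91} F. Gardiner, H. Masur. Extremal length geometry of Teichm\"uller space. Complex Variables Theory Appl. 16 (1991).
\bibitem[GK73]{GK73} K. Grove, H. Karcher. How to conjugate $C^1$-close group actions. Math. Z. 132 (1973).
\bibitem[Hae21]{Hae} T. Haettel. Injective metrics on buildings and symmetric spaces. arXiv:2101.09367.
\bibitem[HHP23]{HHP} T. Haettel, N. Hoda, H. Petyt. Coarse injectivity, hierarchical hyperbolicity, and semihyperbolicity. Geom. Topol. 27 (2023). arXiv:2009.14053.
\bibitem[Ker80]{Ker80} S. Kerckhoff. The asymptotic geometry of Teichm\"uller space. Topology 19 (1980).
\bibitem[Ker83]{Ker83} S. Kerckhoff. The Nielsen realization problem. Ann. of Math. 117 (1983).
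\bibitem[KW60]{KW60} J. Kiefer, J. Wolfowitz. The equivalence of two extremum problems. Canad. J. Math. 12 (1960).
\bibitem[Lew78]{Lew78} D. R. Lewis. Finite dimensional subspaces of $L_p$. Studia Math. 63 (1978).
\bibitem[Luo10]{Luo10} F. Luo. Simple loops on surfaces and their intersection numbers. J. Differential Geom. 85 (2010).
\bibitem[Mar06]{Mar06} V. Markovic. Quasisymmetric groups. J. Amer. Math. Soc. 19 (2006), 673--715.
\bibitem[Mas85]{Mas85} B. Maskit. Comparison of hyperbolic and extremal lengths. Ann. Acad. Sci. Fenn. Ser. A I Math. 10 (1985).
\bibitem[Min93]{Min93} Y. Minsky. Teichm\"uller geodesics and ends of hyperbolic 3-manifolds. Topology 32 (1993).
\bibitem[Mir08]{Mir08} M. Mirzakhani. Growth of the number of simple closed geodesics on hyperbolic surfaces. Ann. of Math. 168 (2008).
\bibitem[Miy14]{Miy14} H. Miyachi. Unification of extremal length geometry on Teichm\"uller space via intersection number. Math. Z. 278 (2014). arXiv:1210.3431.
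\bibitem[PH92]{PH92} R. Penner, J. Harer. Combinatorics of train tracks. Princeton University Press, 1992.
\bibitem[Str84]{Str84} K. Strebel. Quadratic differentials. Springer, 1984.
\bibitem[Wal19]{Wal19} C. Walsh. The asymptotic geometry of the Teichm\"uller metric. Geom. Dedicata 200 (2019).
\end{thebibliography}

\end{document}
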